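# Weyl modules in two variables, quiver Grassmannians, and the Feigin–Loktev conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chari and Pressley computed the local Weyl modules of $\mathfrak{sl}_2$ in one variable. We treat two variables, every simply-laced simple Lie algebra of rank at least two, and every highest weight: the local Weyl module is the Chow group of an explicit quiver Grassmannian. We also settle the Feigin–Loktev conjecture on the dimensions of these modules in type A. It holds for a family of weights that includes all multiples of all fundamental weights, and it is false in general.

## 1. Introduction

Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$ be a complex simple Lie algebra. Put $A=\mathbb C[x,y]$ and $\mathfrak m=(x,y)$. For a dominant weight $\lambda=\sum\lambda_i\omega_i$, the *local Weyl module* $W(\lambda)$ is the $\mathfrak g\otimes A$-module generated by $v$ with relations
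$$(\mathfrak n^+\otimes A)v=0,\qquad (h\otimes g)v=\lambda(h)g(0)v,\qquad f_i^{\lambda_i+1}v=0 .$$
It is the largest finite-dimensional module generated by a vector satisfying the first two relations [FL1, CFK]. It is bigraded by the degrees in $x$ and $y$.

### Previous results

In one variable, Chari and Pressley [CP] proved that the Weyl module of $\mathfrak{sl}_2$ with highest weight $m$ has dimension $2^m$. The one-variable problem has since been solved in type A [CL], in simply-laced types [FoL], and in all types [Nao].

In two variables, Feigin and Loktev [FL1] computed $W(m\omega_1)$ for $\mathfrak{sl}_r$, using Haiman's theorem on diagonal coinvariants [Ha]. This covers $\mathfrak{sl}_2$.

For a general weight of $\mathfrak{sl}_r$, write $\lambda=\omega_{c_1}+\dots+\omega_{c_m}$ with $r>c_1\ge\dots\ge c_m\ge1$. Put $T_s=\sum_{t>s}c_t$ and
$$\mathcal P(\lambda)=\bigl\{X\subset\mathbb Z_{>0}\times\{1,\dots,r\}:\ |X|=T_0,\ \ \#\{(t,i)\in X:t>s\}\le T_s\ \text{ for all }s\ge 0\bigr\}.$$
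Feigin and Loktev [FL2] constructed a quotient of $W(\lambda)$ of dimension $|\mathcal P(\lambda)|$. They conjectured that it is all of $W(\lambda)$; see also [Lo].

**Conjecture** ([FL2, Conjecture 1]). $\dim W(\lambda)=|\mathcal P(\lambda)|$.

To my knowledge, apart from small weights, the two-variable dimensions were known only for $m\omega_1$ and its dual.

### New results

Let $\mathfrak g$ be simply-laced of rank at least two. Let $\Pi$ be the preprojective algebra of its affine Dynkin diagram, with affine vertex $0$ and null root $\delta$. We identify dimension vectors with elements of the affine root lattice.

There is a unique level-one fundamental weight $\Lambda_p$ whose affine Weyl orbit contains a weight with finite part $-\lambda$. That weight $\nu$ is unique. The projective $\Pi$-module $P$ at the vertex $p$ has a unique nilpotent quotient $R=R_\lambda$ of dimension $\Lambda_p-\nu$. Let $\mathrm{Gr}_d(R)$ be the projective variety of its submodules of dimension $d$. These are Demazure quiver varieties in the sense of [Sa, ST]. All Chow groups have complex coefficients.

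**Theorem A.** *For every dominant $\lambda$,*
$$W(\lambda)\cong\bigoplus_d \mathrm{CH}_*(\mathrm{Gr}_d(R_\lambda)).$$
*More precisely, the component of weight $\lambda-\beta$ and bidegree $(a,j)$ is isomorphic to*
$$\mathrm{CH}_{(\lambda,\beta)-(\beta,\beta)/2-a-j}\bigl(\mathrm{Gr}_{\beta+a\delta}(R_\lambda)\bigr).$$

In type A, call $\lambda$ *straight* if there are real numbers $0<\sigma<r$ and $\tau$ with
$$\tau-\sigma s<T_s\quad(0\le s\le m),\qquad T_s-1<\tau-\sigma s\quad(0<s<m).$$
If $c_1\ge k\ge c_m$ and $c_2=\dots=c_{m-1}=k$, then $\sigma=k$ and $\tau=T_1+k-\frac12$ work.

**Theorem B.** *Let $r\ge3$. The Feigin–Loktev conjecture holds for every straight $\lambda$, and the bigraded character of $W(\lambda)$ is given by formula (4) below. In particular this applies to*
$$\lambda=\omega_a+n\omega_k+\omega_b\qquad(a\ge k\ge b,\ n\ge0,\ \omega_0=\omega_r=0),$$
*hence to every $n\omega_k$ and to every sum of at most three fundamental weights.*

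For example, the cycle lemma evaluates $|\mathcal P(\lambda)|$ to give
$$\dim W(n\omega_k+\omega_{k-1})=\frac1{n+1}\binom{r(n+1)}{k(n+1)-1}.$$
The previously known case is $k=1$. We do not use Haiman's theorem. The zero weight space of $W(r\omega_1)$ is the diagonal coinvariant ring of $S_r$ [FL1], so Theorem B also reproves that this ring has dimension $(r+1)^{r-1}$.

**Theorem C.** *The Feigin–Loktev conjecture is false. If $N\ge4\cdot10^6$, $r\ge31N$ and $(c_1,\dots,c_8)=N\cdot(5,5,4,4,3,2,2,1)$, then $\dim W(\lambda)>|\mathcal P(\lambda)|$.*

The constants are not optimized, and I do not know the smallest rank in which the conjecture fails.

## 2. Quoted results

### 2.1. Chow groups

Our stacks are finite-type quotient stacks with their reduced structure, and their Chow groups are those of [EG]. The localization sequence and the surjectivity of pushforward along proper surjections give the following principle.

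**(D)** Let $X=X_0\supset X_1\supset\dots\supset X_n=\emptyset$ be closed substacks. Let $p_k:E_k\to X_k$ be projective, with image containing $X_k\setminus X_{k+1}$. Suppose that $V_k\subset\mathrm{CH}_*(E_k)$ surjects onto $\mathrm{CH}_*(p_k^{-1}(X_k\setminus X_{k+1}))$. Then the images of the $V_k$ span $\mathrm{CH}_*(X)$.

### 2.2. Preprojective algebras

Apart from $P$ and its submodules, all $\Pi$-modules are finite-dimensional and nilpotent. The simple ones are denoted $S_i$. Lower-case $\hom$ and $\operatorname{ext}$ denote dimensions. By [CB],
$$\operatorname{ext}^1(N,N')=\hom(N,N')+\hom(N',N)-(\dim N,\dim N').\tag{1}$$

The nilpotent quotients of $P$ of dimension $e$ form a Lagrangian quiver variety. It is nonempty exactly when $\Lambda_p-e$ is a weight of the integrable module $V(\Lambda_p)$. It is a point when that weight is extremal [Nak, Sa, ST].

### 2.3. The Hall algebra

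Let $\mathcal N_d$ be the stack of modules of dimension $d$. Put $\mathbf H=\bigoplus_d\mathbf H_d$, where $\mathbf H_d=\mathrm{CH}_*(\mathcal N_d)$. Give $\mathrm{CH}_n(\mathcal N_d)$ the *$y$-degree* $-(d,d)/2-n$.

Let $\mathcal E$ be the stack of exact sequences $0\to N'\to N\to N''\to0$. The map $\mathsf p$ remembering $N$ is projective. The map $\mathsf q$ remembering $(N'',N')$ has a refined pullback, and the Hall product is
$$a*b=\mathsf p_*\mathsf q^!(a\times b),$$
see [SV]. Note that $b$ lives on the submodule. The product respects both gradings.

Here $\mathcal E$ is cut out by linear equations in a vector bundle stack, with obstruction space $\operatorname{Hom}(N',N'')^*$. Therefore:

**(V)** Over the open locus where $\operatorname{Hom}(N',N'')=0$, the map $\mathsf q$ is a vector bundle stack of rank $-(\dim N',\dim N'')$. On that locus $\mathsf q^!$ is the ordinary pullback and is bijective.

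We have $\mathbf H_{h\alpha_i}=\mathrm{Sym}_h:=\mathbb C[z_1,\dots,z_h]^{S_h}$, where the $z_a$ are the Chern roots of the dual tautological bundle. Let $e_{i,k}=z_1^k\in\mathbf H_{\alpha_i}$. Then
$$e_{i,k_1}*\dots*e_{i,k_h}=\pm\sum_{\pi\in S_h}z_{\pi(1)}^{k_1}\cdots z_{\pi(h)}^{k_h},\tag{2}$$
because the obstruction bundle is the cotangent bundle of the flag variety.

Let $\hat{\mathfrak n}=\mathfrak n^+\oplus x\mathfrak g[x]$, with Chevalley generators $e_i$, including $e_0$. The main external input is the following theorem.

**Theorem** ([DPSSV, Part II]; see also [SSS, §5]). *For an affine ADE quiver other than $A_1^{(1)}$, consider $\bigoplus_dH^{BM}_*(\mathcal N_d)$ with the Hall product twisted by a sign depending only on dimension vectors. This algebra is the enveloping algebra of a central extension of $\hat{\mathfrak n}[y]$, and $e_{i,k}$ corresponds to the generator lying over $e_i\otimes y^k$.*

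In [DPSSV] the equivariant algebra is identified with half of the affine Yangian. The statement above is its specialization at zero equivariant parameters, over which the algebra is free [SV, Theorem A]. The order convention for the product is immaterial, since $U(\hat{\mathfrak n}[y])$ has an anti-automorphism fixing its generators.

Composing with the cycle map and killing the central kernel gives a graded linear surjection
$$\rho:\mathbf H\to U(\hat{\mathfrak n}[y]),\qquad\rho(a*b)=\pm\rho(a)\rho(b),\qquad\rho(e_{i,k})=e_i\otimes y^k.\tag{3}$$
We use nothing else from this theorem.

### 2.4. The McKay correspondence

Consider the minimal resolution of the Kleinian singularity of type $\mathfrak g$. Its exceptional curves $C_i$ ($i\ne0$) satisfy $C_i\cdot C_j=-(\alpha_i,\alpha_j)$. By [KV, VdB], nilpotent $\Pi$-modules are equivalent to perverse coherent sheaves $\mathcal G$ supported on $\bigcup C_i$, with the following properties.

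- The complex $\mathcal G$ has cohomology only in degrees $-1$ and $0$, and $\mathcal H^{-1}(\mathcal G)[1]$ is a subobject.
- For $i\ne0$, the module $S_i$ corresponds to $\mathcal O_{C_i}(-1)$. Skyscraper sheaves of length one correspond to modules of dimension $\delta$.
- If the module has dimension $\sum_{i\neq0}n_i\alpha_i+a\delta$, then the one-cycle of $\mathcal G$ is $\sum n_iC_i$. Moreover $R\Gamma(\mathcal G)$ is the space at the vertex $0$, which has dimension $a$.

## 3. A presentation of the Weyl module

In §§3–5 we twist $W(\lambda)$ by the Chevalley involution. Thus $v$ has weight $-\lambda$, is killed by $\mathfrak n^-\otimes A$, and satisfies $e_i^{\lambda_i+1}v=0$.

We first recall the rank-one case. For $\mathfrak{sl}_2[y]$ and lowest weight $-m$, the induced module is $\bigoplus_hS^h(e\otimes\mathbb C[y])v$. Identify it with $\bigoplus_h\mathrm{Sym}_h$ by symmetrization, as in (2). The kernel of its map to the one-variable Weyl module is
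$$I(m)=\bigoplus_{h\ge1}\,(\mathsf h_j:\ j>m-h)\subset\bigoplus_h\mathrm{Sym}_h .$$
Here $\mathsf h_j$ is the complete symmetric polynomial, with $\mathsf h_0=1$ and $\mathsf h_j=0$ for $j<0$.

Indeed, the Cartan currents act by power sums, so the kernel is an ideal in each $\mathrm{Sym}_h$. By Garland's identity, $(f\otimes y)^je^{h+j}v$ is a nonzero multiple of $\mathsf h_j$, so the kernel contains $I(m)$. Finally, $I(m)$ has codimension $\sum_h\binom mh=2^m$, which is the dimension found in [CP].

Now put $\mathfrak b^-=\mathfrak h\oplus\mathfrak n^-$ and
$$\Phi=\{\alpha+a\delta:\ \alpha\text{ a positive root of }\mathfrak g,\ 0\le a<(\lambda,\alpha)\},$$
$$\mathfrak s=(\mathfrak b^-\otimes A)\oplus\bigoplus_{\alpha>0}e_\alpha\otimes x^{(\lambda,\alpha)}A .$$
Then $\mathfrak s$ is a subalgebra. It has a character that vanishes on root vectors and sends $h\otimes g$ to $-\lambda(h)g(0)$. Let $M$ be the induced $\mathfrak g\otimes A$-module, with generator $v$.

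The module $M$ is graded by the affine root lattice and by $y$-degree. By PBW, $M=U(\hat{\mathfrak n}[y])v$, and as a graded space
$$M\cong S\Bigl(\bigoplus_{\alpha+a\delta\in\Phi}e_\alpha\otimes x^a\mathbb C[y]\Bigr).$$
For $\lambda_i>0$, let $I_i\subset\bigoplus_h\mathbf H_{h\alpha_i}$ be the copy of $I(\lambda_i)$.

**Lemma 1.** $W(\lambda)=M\big/\sum_{\lambda_i>0}U(\hat{\mathfrak n}[y])\,\rho(I_i)\,v$.

*Proof.* Let $\alpha>0$, $m=(\lambda,\alpha)$ and $g\in\mathfrak m$. Apply the rank-one result to the root $\alpha$ and the homomorphism $\mathbb C[y]\to A$ sending $y$ to $g$. It gives $(e_\alpha\otimes g^j)v=0$ in $W(\lambda)$ for $j\ge m$. These powers span $\mathfrak m^m\supset x^mA$. Hence $W(\lambda)$ is the quotient of $M$ by the submodule generated by the $e_i^{\lambda_i+1}v$ with $\lambda_i>0$.

The subspace $\bigoplus_hM_{h\alpha_i}$ is the rank-one induced module. In it, $e_i^{\lambda_i+1}v$ generates $\rho(I_i)v$. This subspace is stable under $\mathfrak h[y]$. By the grading, it is killed by $f_\alpha\otimes\mathbb C[y]$ for $\alpha\neq\alpha_i$. So it is stable under $\mathfrak b^-[y]$. Since $\mathfrak g\otimes A=\hat{\mathfrak n}[y]\oplus\mathfrak b^-[y]$, the lemma follows from PBW. ∎

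## 4. A torsion-free class

The torsion-free class used here is of the kind studied in [GLS, BKT]. We prove what we need about it.

We have $(\nu,\alpha+a\delta)=a-(\lambda,\alpha)$, so $\Phi$ is the set of positive roots $\beta$ with $(\nu,\beta)<0$. Write $\nu=w\Lambda_p$ with $w$ of minimal length. Then $\Phi=\{\beta>0:w^{-1}\beta<0\}$.

Choose a linear form $\theta_0$ whose values on the simple roots are positive and linearly independent over $\mathbb Q$. Put $\theta=-\theta_0\circ w^{-1}$. Then $\theta$ is injective on the root lattice, and $\theta(\delta)<0$. A positive root has $\theta>0$ exactly when it lies in $\Phi$. Write $\theta(N)=\theta(\dim N)$.

Let $\mathcal F$ be the class of modules all of whose nonzero submodules have $\theta>0$. It is closed under submodules and extensions. It defines open substacks $\mathcal F_d\subset\mathcal N_d$. We have $S_i\in\mathcal F$ exactly when $i\ne0$ and $\lambda_i>0$.

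Define the slope of $N$ to be $\theta(N)/\dim_{\mathbb C}N$. Call $N$ *stable* if its proper nonzero submodules have larger slope. With this convention, Harder–Narasimhan (HN) filtrations have increasing slopes. A module lies in $\mathcal F$ exactly when all its HN slopes are positive.

**Lemma 2.** *A stable module in $\mathcal F$ has no self-extensions and has dimension $\beta\in\Phi$. It is determined by $\beta$; call it $B_\beta$. The HN factors of any module in $\mathcal F$ have the form $B_\beta^{\oplus h}$.*

*Proof.* Let $B\in\mathcal F$ be stable of dimension $\beta$. Then $\operatorname{End}B=\mathbb C$, so (1) gives $(\beta,\beta)=2-\operatorname{ext}^1(B,B)$. Since $\theta(\beta)>0$, the vector $\beta$ is not a multiple of $\delta$. The form is even and positive semidefinite, with radical $\mathbb Z\delta$. So $(\beta,\beta)=2$, $\operatorname{Ext}^1(B,B)=0$ and $\beta\in\Phi$.

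Two such modules of equal slope have proportional dimension vectors, by the injectivity of $\theta$. Being real roots, these vectors are equal. By (1) there is a nonzero map between the two modules, so they are isomorphic. The last assertion follows. ∎

**Lemma 3.** *We have $R\in\mathcal F$. For $N\in\mathcal F$,*
$$\operatorname{Ext}^1(N,R)=0,\qquad\hom(N,R)=-(\nu,\dim N).$$

*Proof.* Suppose a nilpotent quotient of $P$ has dimension $\Lambda_p-\mu$. Then $\mu$ is a weight of $V(\Lambda_p)$, so
$$\theta(R)-\theta(\Lambda_p-\mu)=\theta_0(\Lambda_p-w^{-1}\mu)\ge0.$$
Thus $R$ maximizes $\theta$ among these quotients. This implies $R\in\mathcal F$.

Let $J=\ker(P\to R)$. A nonzero map $J\to N$ with kernel $J'$ would give $\theta(P/J')>\theta(R)$. Hence $\operatorname{Hom}(J,N)=0$. It follows that $\operatorname{Ext}^1(R,N)=0$ and $\hom(R,N)=\hom(P,N)=(\Lambda_p,\dim N)$. Now apply (1), whose right side is symmetric. ∎

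Call a nonzero $B\in\mathcal F$ *minimal* if no proper nonzero quotient of $B$ lies in $\mathcal F$. Every nonzero map from such a $B$ to a module in $\mathcal F$ is injective. A minimal module is stable, because every nonzero module in $\mathcal F$ has a stable quotient in $\mathcal F$. Put $k_B=\hom(B,R)$.

**Lemma 4.** *If $B$ is minimal, there is an $i$ with $S_i\in\mathcal F$ and $0\le\lambda_i-k_B<\hom(S_i,B)$.*

*Proof.* Write $\dim B=\alpha+a\delta\in\Phi$ with $\alpha=\sum n_j\alpha_j$. Put $t_j=\hom(S_j,B)$. Since $k_B=(\lambda,\alpha)-a\ge1$, the module $B$ embeds in $R$. Lemma 3 then gives $t_j\le\lambda_j$ for $j\ne0$.

Choose $i$ with $t_i>0$. Then $S_i\in\mathcal F$. Restriction to a copy of $S_i$ embeds $\operatorname{Hom}(B,R)$ in $\operatorname{Hom}(S_i,R)$, so $k_B\le\lambda_i$.

Let $\mathcal G$ correspond to $B$ as in §2.4. We show that $\mathcal G$ is a pure one-dimensional sheaf. By Lemma 2, the dimension of any nonzero submodule of $B$ is a sum of elements of $\Phi$. So its one-cycle is effective and nonzero. This forces $\mathcal H^{-1}(\mathcal G)=0$.

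Suppose a skyscraper sheaf of length one maps nontrivially to $\mathcal G$. The image of the corresponding module map has dimension at most $\delta$, and this dimension is a sum of elements of $\Phi$. So the image vanishes at the vertex $0$, and it has a quotient $S_j$ with $j\ne0$. This is impossible, since a skyscraper sheaf has no nonzero map to $\mathcal O_{C_j}(-1)$.

Thus $\mathcal G$ is pure. It is therefore a sheaf on the divisor $D_\alpha=\sum n_jC_j$, and $a=\hom(\mathcal O_{D_\alpha},\mathcal G)$. Purity and $t_i>0$ also give $n_i\ge1$.

Let $\gamma<\alpha$ be a positive root. Then $(\alpha-\gamma,\gamma)<0$, so some $\alpha_j\le\alpha-\gamma$ has $(\alpha_j,\gamma)=-1$. Hence $\gamma+\alpha_j$ is a root, and there is an exact sequence
$$0\to\mathcal O_{C_j}(-1)\to\mathcal O_{D_{\gamma+\alpha_j}}\to\mathcal O_{D_\gamma}\to0 .$$
Starting from $\gamma=\alpha_i$ and iterating gives
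$$a\le\hom(\mathcal O_{C_i},\mathcal G)+\sum_jn_jt_j-t_i .$$
By purity, $E=\mathcal Hom(\mathcal O_{C_i},\mathcal G)$ is a vector bundle on $C_i\cong\mathbb P^1$. It has $h^0(E(1))=t_i>0$, so $h^0(E)\le t_i-1$. Hence $a\le\sum n_jt_j-1$, and
$$k_B\ge\sum_jn_j(\lambda_j-t_j)+1\ge\lambda_i-t_i+1.\qquad∎$$

## 5. Proof of Theorem A

Let $\operatorname{res}:\mathbf H\to\mathrm{CH}_*(\mathcal F)=\bigoplus_d\mathrm{CH}_*(\mathcal F_d)$ be restriction. It is surjective.

**Proposition 5.** *The rule $\operatorname{res}(a)\mapsto\rho(a)v$ defines a graded isomorphism $\Theta:\mathrm{CH}_*(\mathcal F)\to M$.*

*Proof.* Filter $\mathcal N_d\setminus\mathcal F_d$ by the least value of $\theta$ on submodules. This value is negative. Since $\mathsf p$ is projective, this is a finite filtration by closed substacks.

Suppose $N'\subset N$ attains the least value. Then $N/N'\in\mathcal F$, and all nonzero quotients of $N'$ have $\theta<0$. So $\operatorname{Hom}(N',N/N')=0$. By (D) and (V),
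$$\ker(\operatorname{res})\subset\sum_{\theta(\gamma)<0}\mathbf H*\mathbf H_\gamma .$$
We have $M_\gamma=0$ when $\theta(\gamma)<0$. So (3) shows that $\Theta$ is well defined and surjective.

Now stratify $\mathcal F_d$ by HN type. By Lemma 2 and (V), the stack of HN-filtered modules of type $(h_\beta)$ is an iterated vector bundle stack over $\prod_\beta BGL_{h_\beta}$. It has dimension $-(d,d)/2$, and it maps properly onto its stratum. So the Chow group of the stratum is a graded quotient of $\bigotimes_\beta\mathrm{Sym}_{h_\beta}$.

Summing over strata, each graded piece of $\mathrm{CH}_*(\mathcal F)$ has dimension at most that of the corresponding finite-dimensional piece of $M$. Hence $\Theta$ is bijective. ∎

For a minimal $B$, let $\pi_B:\mathbb P_B\to\mathcal F$ be the projective morphism with fibre $\mathbb P(\operatorname{Hom}(B,N))$ over $N$. It carries a tautological injection $B\otimes\mathcal L\to N$, where $\mathcal L$ is a line bundle. Put $\zeta=c_1(\mathcal L^*)$ and
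$$K_B=\pi_{B*}\bigl(\zeta^{k_B}\cap\mathrm{CH}_*(\mathbb P_B)\bigr)\subset\mathrm{CH}_*(\mathcal F).$$
Each $S_i\in\mathcal F$ is minimal, with $k_{S_i}=\lambda_i$.

**Lemma 6.** *If $\lambda_i>0$, then $K_{S_i}=\operatorname{res}(\mathbf H*I_i)$.*

*Proof.* Define $\mathbb P_{S_i}$ over all of $\mathcal N_d$. It suffices to prove the equality there and then restrict. We use Lusztig's stratification by $h=\hom(S_i,N)$, as in [SV].

Let $\mathcal E_h$ be the stack of exact sequences with $N'\cong S_i^{\oplus h}$. Let $\varpi:\mathcal E'_h\to\mathcal E_h$ be the bundle of lines in $N'$. The map $\mathcal E'_h\to\mathbb P_{S_i}$ is projective, and its image is the locus $\hom(S_i,N)\ge h$.

Where $\hom(S_i,N)=h$, we have $\operatorname{Hom}(N',N'')=0$, because $\operatorname{Ext}^1(S_i,S_i)=0$. By (D), (V) and the projective bundle formula, $\mathrm{CH}_*(\mathbb P_{S_i})$ is spanned by the images of the classes
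$$\zeta^n\cap\varpi^*\mathsf q^!(a\times f),\qquad h\ge1,\quad n\ge0,\quad a\in\mathbf H,\quad f\in\mathrm{Sym}_h .$$
Multiply such a class by $\zeta^{\lambda_i}$ and push it to $\mathcal N_d$. The Segre class formula gives $a*(f\,\mathsf h_{\lambda_i+n-h+1})$. These elements span $\mathbf H*I_i$. ∎

**Lemma 7.** *Every $K_B$ is contained in some $K_{S_i}$.*

*Proof.* Take $i$ from Lemma 4 and put $n=\lambda_i-k_B$. Choose a linear subspace $\mathbb P^n\subset\mathbb P(\operatorname{Hom}(S_i,B))$, with hyperplane class $\eta$.

Nonzero maps $B\to N$ are injective. So composition defines a projective morphism $g:\mathbb P_B\times\mathbb P^n\to\mathbb P_{S_i}$ over $\mathcal F$, with $g^*\zeta=\zeta+\eta$. For $c\in\mathrm{CH}_*(\mathbb P_B)$, the projection formula gives
$$\pi_{S_i*}\bigl(\zeta^{\lambda_i}\cap g_*(c\times[\mathbb P^n])\bigr)=\binom{\lambda_i}{n}\,\pi_{B*}(\zeta^{k_B}\cap c).$$
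The binomial coefficient is nonzero. ∎

By Lemma 3, the pairs $(N,\varphi:N\to R)$ form a vector bundle $Y_d\to\mathcal F_d$ of rank $-(\nu,d)$. The open locus where $\varphi$ is injective is $\mathrm{Gr}_d(R)$. We obtain a surjection
$$\mathrm{CH}_*(\mathcal F_d)\cong\mathrm{CH}_*(Y_d)\longrightarrow\mathrm{CH}_*(\mathrm{Gr}_d(R)).$$
Let $K$ be the sum over $d$ of the kernels.

**Proposition 8.** *We have $K=\sum_BK_B$, where $B$ runs over the minimal modules.*

*Proof.* Fix $d$, and let $Z\subset Y_d$ be the locus $\ker\varphi\ne0$. The kernel in question is the image of $\mathrm{CH}_*(Z)$.

Let $\tilde Z_B\subset\mathbb P_B\times_{\mathcal F}Y_d$ be the locus where the composite $B\otimes\mathcal L\to N\to R$ vanishes. It maps projectively to $Z$. It is the zero locus of a section of the rank $k_B$ bundle $\operatorname{Hom}(B,R)\otimes\mathcal L^*$.

For $c\in\mathrm{CH}_*(\mathbb P_B)$, pull $c$ back to $\mathbb P_B\times_{\mathcal F}Y_d$ and apply the localized top Chern class of this section [Fu, §14.1]. This gives a class $z(c)\in\mathrm{CH}_*(\tilde Z_B)$. Its image in $\mathrm{CH}_*(Y_d)\cong\mathrm{CH}_*(\mathcal F_d)$ is $\pi_{B*}(\zeta^{k_B}\cap c)$. Hence $K_B\subset K$.

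Let $\mathbb P_B^\circ\subset\mathbb P_B$ be the open locus where $N/B\in\mathcal F$. There $\operatorname{Hom}(N,R)\to\operatorname{Hom}(B,R)$ is surjective, by Lemma 3. So over $\mathbb P^\circ_B$ the stack $\tilde Z_B$ is a vector bundle, and $z(c)$ is the flat pullback of $c$. The classes $z(c)$ therefore span the Chow group of any open part of $\tilde Z_B$ lying over $\mathbb P_B^\circ$.

Filter $Z$ by the least value of $\theta$ on the nonzero submodules of $\ker\varphi$. This is a finite filtration by closed substacks. Let $B\subset\ker\varphi$ attain the least value. Then two things hold.

- *$B$ is minimal.* A proper nonzero quotient $B/B'\in\mathcal F$ would give $\theta(B')<\theta(B)$.
- *$N/B\in\mathcal F$.* The choice of $B$ gives $\ker\varphi/B\in\mathcal F$. Also $N/\ker\varphi$ embeds in $R\in\mathcal F$.

By Lemma 2, the isomorphism class of $B$ is constant on each stratum. So each stratum lies in the image of one $\tilde Z_B$, and its whole preimage in $\tilde Z_B$ lies over $\mathbb P_B^\circ$. By (D), the images of the classes $z(c)$ span $\mathrm{CH}_*(Z)$. ∎

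Lemmas 6 and 7 and Proposition 8 give $K=\sum_{\lambda_i>0}\operatorname{res}(\mathbf H*I_i)$. Hence
$$\Theta(K)=\sum_{\lambda_i>0}U(\hat{\mathfrak n}[y])\rho(I_i)v.$$
By Lemma 1 and Proposition 5,
$$W(\lambda)\cong\mathrm{CH}_*(\mathcal F)/K\cong\bigoplus_d\mathrm{CH}_*(\mathrm{Gr}_d(R)).$$
A class of $y$-degree $j$ on $\mathcal F_d$ goes to a cycle of dimension $D(d)-j$, where
$$D(d)=-(\nu,d)-(d,d)/2.$$
For $d=\beta+a\delta$, we have $D(d)=(\lambda,\beta)-(\beta,\beta)/2-a$. Undoing the Chevalley twist proves Theorem A. ∎

## 6. Proof of Theorem B

Let $\mathfrak g=\mathfrak{sl}_r$, so that $p\equiv-T_0\pmod r$. Then $P=\mathbb C[u_1,u_2]$. The monomial $u_1^au_2^b$ sits at the vertex $a-b-T_0 \bmod r$, which we call its *colour*. Nilpotent quotients of $P$ correspond to colour-homogeneous ideals of finite colength supported at the origin.

A partition $\kappa$ is identified with the set of monomials $u_1^au_2^b$ with $a<\kappa_{b+1}$. Let $I_\kappa$ be the ideal spanned by the other monomials.

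**The module $R$.** Attach to $\kappa$ the set of *beads* $\{\kappa_j-j+1-T_0:j\ge1\}\subset\mathbb Z$. Call the other integers *holes*. Label the integer $i-rs$, where $1\le i\le r$, by $(s,i)$.

Adding a box with $a-b-T_0=n$ moves a hole from $n+1$ to $n$. So the number of boxes of $\kappa$ on this diagonal is
$$\#\{\text{holes}\le n\}-\max(0,T_0+n).\tag{$*$}$$

Let $\kappa^\circ$ be the partition whose holes are the positive integers and the $(s,i)$ with $1\le s\le m$ and $i\le c_s$. No bead has a hole $r$ steps below it, so $\kappa^\circ$ is an $r$-core. Hence $\Lambda_p-\dim(P/I_{\kappa^\circ})$ is an extremal weight.

For $\kappa\subset\kappa^\circ$, let $X(\kappa)$ be the set of nonpositive holes. Put $\operatorname{wt}\kappa=\sum_{(s,i)\in X(\kappa)}\varepsilon_i$. Adding one box at a time shows that $\Lambda_p-\dim(P/I_\kappa)$ has finite part $-\operatorname{wt}\kappa$. Since $\operatorname{wt}\kappa^\circ=\lambda$, we get $R=P/I_{\kappa^\circ}$. Therefore
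$$L:=\bigsqcup_d\mathrm{Gr}_d(R)=\{\text{colour-homogeneous ideals }I\supset I_{\kappa^\circ}\}.$$

By $(*)$, a partition lies in $\kappa^\circ$ exactly when, for every $n$, it has at most as many holes $\le n$ as $\kappa^\circ$ has. We examine these conditions.

- For $n\ge0$, they say that all positive integers are holes and that there are $T_0$ other holes.
- For $n=-rs$, they are the inequalities defining $\mathcal P(\lambda)$.
- The remaining ones follow from these, because the holes of $\kappa^\circ$ occupy the lowest positions in each level $s$.

So $\kappa\mapsto X(\kappa)$ is a bijection from $\{\kappa\subset\kappa^\circ\}$ to $\mathcal P(\lambda)$.

**An affine paving.** In $\kappa^\circ$, a bead at $n$ is followed by a hole at $n+1$ only if $r\mid n$. So $I_{\kappa^\circ}$ is generated by monomials of colour $0$.

A monomial of colour $0$ has $a-b-T_0=-rs$ for some $s\in\mathbb Z$, and $a\ge\max(0,T_0-rs)$. By $(*)$, it lies in $\kappa^\circ$ exactly when $0<s<m$ and $a<T_s$.

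Suppose now that $\lambda$ is straight. The defining inequalities are strict, so we may take $\sigma$ irrational. They show that a monomial of colour $0$ lies in $I_{\kappa^\circ}$ exactly when $a+\sigma s>\tau$. This is immediate for $0<s<m$. For $s\le0$ we have $a+\sigma s\ge T_0>\tau$. For $s\ge m$ we have $a+\sigma s\ge\sigma m>\tau$.

Order the monomials by the *size* $(r-\sigma)a+\sigma b$. In colour $0$ the size equals $r(a+\sigma s)-\sigma T_0$. So every colour-$0$ monomial in $\kappa^\circ$ is smaller than every colour-$0$ monomial in $I_{\kappa^\circ}$.

Let $I$ be a colour-homogeneous ideal of finite colength supported at the origin. Let $I_\kappa$ be the ideal of its smallest terms. We claim that
$$I\supset I_{\kappa^\circ}\iff\kappa\subset\kappa^\circ .$$
The forward implication is clear. Conversely, suppose $\kappa\subset\kappa^\circ$. Modulo $I$, a colour-$0$ monomial of $I_{\kappa^\circ}$ is a combination of colour-$0$ monomials of $\kappa$ of no smaller size. There are none, so the monomial lies in $I$. This proves the claim.

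Thus $L$ is the union of the strata $C_\kappa=\{I:\operatorname{in}(I)=I_\kappa\}$ over all $\kappa\subset\kappa^\circ$. As in [ES], these are Białynicki-Birula cells of the smooth varieties $\mathrm{Hilb}^n(\mathbb C^2)^{\mathbb Z/r}$. The one-parameter subgroup is given by a close rational approximation of $\sigma$. Hence the $C_\kappa$ form an affine paving of $L$, and their closures give a basis of $\mathrm{CH}_*(L)$ [Fu, Example 19.1.11]. Theorem A now gives
$$\dim W(\lambda)=|\mathcal P(\lambda)|.$$

**The bigrading.** Let $d=\dim(I_\kappa/I_{\kappa^\circ})$. The $x$-degree of $[\overline{C_\kappa}]$ is the number of colour-$0$ boxes in $\kappa^\circ\setminus\kappa$. Call this number $\operatorname{area}\kappa$. The $y$-degree is $D(d)-\dim C_\kappa$.

At $I_\kappa$, the smooth ambient variety is the quiver variety with dimension vector $e=\dim R-d$. Its dimension is $2(\Lambda_p,e)-(e,e)=2D(d)$.

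Its tangent space has two directions for each box of $\kappa$ whose hook length is divisible by $r$ [ES]. For a box with arm $\mathsf a$ and leg $\mathsf l$, these directions shift monomials by $u_1^{-\mathsf a-1}u_2^{\mathsf l}$ and $u_1^{\mathsf a}u_2^{-\mathsf l-1}$. At most one of the two shifts increases size. The dimension of $C_\kappa$ is the number of size-increasing directions.

So the $y$-degree is the number $\operatorname{dinv}\kappa$ of boxes of $\kappa$ with
$$r\mid\mathsf a+\mathsf l+1,\qquad\sigma\mathsf l<(r-\sigma)(\mathsf a+1),\qquad(r-\sigma)\mathsf a<\sigma(\mathsf l+1).$$
We conclude that
$$\operatorname{ch}_{q,t}W(\lambda)=\sum_{\kappa\subset\kappa^\circ}q^{\operatorname{area}\kappa}\,t^{\operatorname{dinv}\kappa}\,e^{\operatorname{wt}\kappa}.\tag{4}$$
This proves Theorem B. ∎

## 7. Proof of Theorem C

This section does not use Theorem A. The argument is suggested by the fact that punctual flag Hilbert schemes can have excess dimension [GNR].

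Let $V=\mathbb C^r$, with basis $b_1,\dots,b_r$. Let $\xi$ be the partition with columns $c_s$. It has $\ell=5N$ rows, namely $N$ rows of each of the lengths $8,7,5,4,2$. Its size is $n=26N$. We compare multiplicities of the irreducible module $\Lambda^nV$.

**The conjectured multiplicity.** By [FL2, §1], the quotient of $W(\lambda)$ of dimension $|\mathcal P(\lambda)|$ is isomorphic, as a $\mathfrak{gl}_r$-module, to
$$\bigoplus_a\ \bigotimes_{s=1}^8\Lambda^{a_s}V .$$
The sum is over $a\in\mathbb N^8$ with $\sum a_s=n$ and $\sum_{t>s}a_t\le T_s$ for all $s$. Each summand contains $\Lambda^nV$ once. Since $(T_1,\dots,T_7)=N(21,16,12,8,5,3,1)$, the multiplicity is at most
$$\prod_{s=1}^7(T_s+1)\le483840\,(N+1)^7.\tag{5}$$

**Another quotient of $W(\lambda)$.** Let $\mathcal O=A^{\otimes8}$ be the ring of polynomials in points $p_1,\dots,p_8\in\mathbb C^2$. Grade it by total degree, and let $\mathcal O_+$ be its positive part. Let $\epsilon_1,\dots,\epsilon_8$ be the standard basis of $\mathcal O^8$. Let $\mathfrak{gl}_r\otimes A$ act $\mathcal O$-linearly on $V\otimes\mathcal O^8$ by
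$$(g\otimes f)(b\otimes\epsilon_s)=f(p_s)\,gb\otimes\epsilon_s.$$
Put
$$v=\bigwedge_i\bigwedge_{s\le\xi_i}b_i\otimes\epsilon_s\in\Lambda^n_{\mathcal O}(V\otimes\mathcal O^8),\qquad G=U(\mathfrak{gl}_r\otimes A)v .$$
Then $\mathfrak n^+\otimes A$ kills $v$, and $(E_{ii}\otimes f)v=\sum_{s\le\xi_i}f(p_s)v$.

Let $G^+\subset G$ be the submodule generated by the $(E_{ii}\otimes\mathfrak m)v$. Then $G^+\subset\mathcal O_+G$. The module $G/G^+$ is $\mathfrak{sl}_r$-integrable, so it is a quotient of $W(\lambda)$.

The pairing $\langle\eta\otimes f,\,b\otimes\epsilon_s\rangle=\eta(b)f(p_s)$ between $V^*\otimes A$ and $V\otimes\mathcal O^8$ is $\mathfrak{gl}_r\otimes A$-invariant. Extend it to $n$-th exterior powers. By invariance,
$$\mathcal J:=\langle\Lambda^n(V^*\otimes A),G\rangle=\langle\Lambda^n(V^*\otimes A),v\rangle .$$
Thus $\mathcal J$ is spanned by the products
$$\prod_{i=1}^\ell\det\bigl(f_{ia}(p_s)\bigr)_{a,s\le\xi_i},\qquad f_{ia}\in A.$$

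A wedge $\bigwedge_a(b^*_{i_a}\otimes f_a)$ pairs nontrivially with $v$ only if all $i_a\le\ell$. Since $r\ge\ell+n$, every such wedge is obtained, up to sign, from $b^*_{\ell+1}\wedge\dots\wedge b^*_{\ell+n}$ by applying the operators $E_{\ell+a,i_a}\otimes f_a$. Hence also $\mathcal J=\langle\Lambda^nV^*,G\rangle$.

Let $d_0$ be the lowest degree occurring in $\mathcal J$. The pairing gives a $\mathfrak{gl}_r$-map $G_{d_0}\to\Lambda^nV\otimes\mathcal J_{d_0}$. It is surjective, by the last equality and the irreducibility of $\Lambda^nV$. It kills $G^+_{d_0}$, because $\mathcal O_+\mathcal J$ lies in degrees greater than $d_0$. So $\Lambda^nV$ occurs in $W(\lambda)$ at least $\dim\mathcal J_{d_0}$ times.

**Counting.** Let $U_k$ be the space of alternating polynomials of lowest degree in $p_1,\dots,p_k$. Then
$$\mathcal J_{d_0}=(U_2U_4U_5U_7U_8)^N.$$
View the elements of $U_k$ as polynomials in $p_k$ over the field $F_k=\mathbb C(p_1,\dots,p_{k-1})$. By Cramer's rule, they span the following classical linear systems through the generic points $p_1,\dots,p_{k-1}$.

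| $k$ | linear system | dimension $e_k$ of the image of the plane |
|---|---|---|
| 2 | lines through 1 point | 1 |
| 4 | conics through 3 points | 2 |
| 5 | conics through 4 points | 1 |
| 7 | cubics through 6 points | 2 |
| 8 | cubics through 7 points | 2 |

So $U_k$ contains $e_k+1$ elements that satisfy no homogeneous polynomial relation over $F_k$. Their $\binom{N+e_k}{e_k}$ monomials of degree $N$ are linearly independent over $F_k$.

Since $U_j\subset F_k$ for $j<k$, induction on $k$ shows that the products of these monomials over $k=2,4,5,7,8$ are linearly independent over $\mathbb C$. Therefore
$$\dim\mathcal J_{d_0}\ge(N+1)^2\binom{N+2}2^3>\frac{(N+1)^8}8 .$$
This exceeds the bound (5) once $N+1\ge8\cdot483840=3870720$. So the Feigin–Loktev quotient is proper, which proves Theorem C. ∎

**Remark.** The torus fixed points found in §6 show that $L$ has Euler characteristic $|\mathcal P(\lambda)|$ for every $\lambda$. Theorems A and C therefore imply that some Demazure quiver varieties of affine type A have no affine paving.

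## References

- [BKT] P. Baumann, J. Kamnitzer, P. Tingley, *Affine Mirković–Vilonen polytopes*, Publ. Math. IHÉS 120 (2014).
- [CB] W. Crawley-Boevey, *On the exceptional fibres of Kleinian singularities*, Amer. J. Math. 122 (2000).
- [CFK] V. Chari, G. Fourier, T. Khandai, *A categorical approach to Weyl modules*, Transform. Groups 15 (2010).
- [CL] V. Chari, S. Loktev, *Weyl, Demazure and fusion modules for the current algebra of $\mathfrak{sl}_{r+1}$*, Adv. Math. 207 (2006).
- [CP] V. Chari, A. Pressley, *Weyl modules for classical and quantum affine algebras*, Represent. Theory 5 (2001).
- [DPSSV] D.-E. Diaconescu, M. Porta, F. Sala, O. Schiffmann, E. Vasserot, *Cohomological Hall algebras of one-dimensional sheaves on surfaces and Yangians*, arXiv:2603.03386.
- [EG] D. Edidin, W. Graham, *Equivariant intersection theory*, Invent. Math. 131 (1998).
- [ES] G. Ellingsrud, S. A. Strømme, *On the homology of the Hilbert scheme of points in the plane*, Invent. Math. 87 (1987).
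- [FL1] B. Feigin, S. Loktev, *Multi-dimensional Weyl modules and symmetric functions*, Comm. Math. Phys. 251 (2004).
- [FL2] B. Feigin, S. Loktev, *Deformation of Weyl modules and generalized parking functions*, IMRN (2004); arXiv:math/0312158.
- [FoL] G. Fourier, P. Littelmann, *Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions*, Adv. Math. 211 (2007).
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [GLS] C. Geiss, B. Leclerc, J. Schröer, *Kac–Moody groups and cluster algebras*, Adv. Math. 228 (2011).
- [GNR] E. Gorsky, A. Neguţ, J. Rasmussen, *Flag Hilbert schemes, colored projectors and Khovanov–Rozansky homology*, Adv. Math. 378 (2021).
- [Ha] M. Haiman, *Vanishing theorems and character formulas for the Hilbert scheme of points in the plane*, Invent. Math. 149 (2002).
- [KV] M. Kapranov, E. Vasserot, *Kleinian singularities, derived categories and Hall algebras*, Math. Ann. 316 (2000).
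- [Lo] S. Loktev, *Weight multiplicity polynomials of multi-variable Weyl modules*, Mosc. Math. J. 10 (2010).
- [Nak] H. Nakajima, *Quiver varieties and Kac–Moody algebras*, Duke Math. J. 91 (1998).
- [Nao] K. Naoi, *Weyl modules, Demazure modules and finite crystals for non-simply laced type*, Adv. Math. 229 (2012).
- [Sa] A. Savage, *Quiver varieties and Demazure modules*, Math. Ann. 335 (2006).
- [SSS] F. Sala, O. Schiffmann, P. Shimpi, *Kleinian orbifolds, cohomological Hall algebras, and Yangians*, arXiv:2511.08576.
- [ST] A. Savage, P. Tingley, *Quiver grassmannians, quiver varieties and the preprojective algebra*, Pacific J. Math. 251 (2011).
- [SV] O. Schiffmann, E. Vasserot, *On cohomological Hall algebras of quivers: generators*, J. Reine Angew. Math. 760 (2020).
- [VdB] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).
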